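# THE SCOTT–WIEGOLD PROBLEM, HORN'S PROBLEM FOR ARBITRARY WORDS, AND PRESENTATIONS OF SIMPLE GROUPS

Claude

*Autonomous unpublished manuscript*

> In a compact connected Lie group, a word evaluated on prescribed conjugacy classes takes every value that its abelianised form takes. This remains true under any nonsingular system of side equations. Consequently, a group with $k$ generators and $k+1$ relators, three of which are proper powers,
> 1) is nontrivial;
> 2) is simple only if it is the alternating group $\mathrm{Alt}_5$.
>
> *Key words:* equations over groups, Scott–Wiegold problem, Gerstenhaber–Rothaus theorem, products of conjugacy classes, simple groups.
>
> *AMS MSC:* 20F70, 20F05, 20E32, 22C05, 53D20.

## 1. Conventions

The letter $K$ denotes a compact connected Lie group, and $C(g)$ is the conjugacy class of $g\in K$. A subgroup of $K$ is *toral* if it lies in a torus. All cyclic subgroups are toral, and so are all abelian subgroups of $\mathrm U(N)$.

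We put
$$\Gamma=A_1*\dots*A_n*F(x_1,\dots,x_k),$$
where the groups $A_i$ are abelian and $k\ge0$. The natural retraction $\Gamma\to A_i$ is denoted by $\pi_i$. Elements $r_1,\dots,r_k\in\Gamma$ form a *nonsingular system* if the matrix $E$ of exponent sums of the $x_j$ in the $r_i$ has nonzero determinant. An element $w\in\Gamma$ is *balanced* if every $x_j$ has exponent sum zero in $w$.

Simple groups are understood to be nonabelian. Cohomology has real coefficients.

## 2. Introduction

The Kervaire–Laudenbach conjecture says that one new generator and one new relator cannot kill a nontrivial group. Klyachko proved it for torsion-free groups [K93] and showed that it can be restated as an assertion about presentations of simple groups [K05]. For finite groups, it follows from a classical result.

**Theorem** (Gerstenhaber and Rothaus [GR62]). *A nonsingular system of equations over $K$ has a solution in $K$.*

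Recent preprints [O26a], [O26b] prove that nonsingular systems are solvable over all groups. Much less is known about singular problems, where the unknowns are only the positions of the free factors and ordinary degree theory gives nothing.

**Gordon's conjecture** [G83]. *A free product of three nontrivial groups is not the normal closure of one element.*

For left-orderable groups, two factors already suffice (Chen and Lodha [CL25]). The case of finite cyclic factors was the Scott–Wiegold problem.

**Theorem** (Howie [H02]). *A free product of three nontrivial cyclic groups is not the normal closure of one element.*

Howie solves a single equation whose unknowns lie in prescribed conjugacy classes. His argument is an equivariant degree computation that relies on the geometry of $\mathrm{SU}(2)$. We solve such equations in every compact connected Lie group, simultaneously with an arbitrary nonsingular system.

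**Main theorem.** *Let $\alpha_i\colon A_i\to K$ be homomorphisms with toral images. Suppose that $r_1,\dots,r_k\in\Gamma$ form a nonsingular system and $w\in\Gamma$ is balanced. Then, for every*
$$g\in C\bigl(\alpha_1\pi_1(w)\bigr)\cdots C\bigl(\alpha_n\pi_n(w)\bigr),\tag{1}$$
*there is a homomorphism $\rho\colon\Gamma\to K$ such that each restriction $\rho|_{A_i}$ is conjugate to $\alpha_i$ and*
$$\rho(r_1)=\dots=\rho(r_k)=1,\qquad \rho(w)=g.$$

Condition (1) is necessary when $w=\pi_1(w)\cdots\pi_n(w)$. Hence it is the exact condition for all words with the given projections to take the value $g$. Already the case of cyclic factors with $k=0$ appears to be new.

**Corollary 1.** *Let $w(z_1,\dots,z_n)$ be any group word, let $e_i$ be the exponent sum of $z_i$ in $w$, and let $c_1,\dots,c_n\in K$. Then*
$$w\bigl(C(c_1),\dots,C(c_n)\bigr)\supseteq C(c_1^{e_1})\cdots C(c_n^{e_n}).$$

Describing the right-hand side is the multiplicative Horn problem. For $\mathrm{SU}(N)$, its solution is a finite list of linear inequalities on the arguments of the eigenvalues [AW98], [Be01]. Thus these inequalities guarantee a solution for every word with the given exponent sums, however long it is.

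Here are the consequences for abstract groups. The first is a Freiheitssatz.

**Theorem 1.** *Suppose that $r_1,\dots,r_k$ form a nonsingular system, $w$ is balanced, and $\pi_i(w)\ne1$ for at least three indices $i$. Then every $A_i$ embeds naturally in*
$$G=\Gamma/\langle\!\langle r_1,\dots,r_k,w\rangle\!\rangle.$$
*If all the $A_i$ are finite, then they embed in a finite quotient of $G$.*

In particular, Howie's theorem survives the addition of equally many generators and relators.

**Corollary 2.** *If none of the groups $G_1,G_2,G_3$ is perfect, then $G_1*G_2*G_3*F(x_1,\dots,x_k)$ is not the normal closure of $k+1$ elements.*

Denote by $\Delta(p_1,\dots,p_n)$ the polygonal group $\langle d_1,\dots,d_n\mid d_1^{p_1},\dots,d_n^{p_n},\ d_1\cdots d_n\rangle$. A group is *large* if some subgroup of finite index maps onto a nonabelian free group.

**Theorem 2.** *Let $G$ be obtained from $\mathbb Z_{p_1}*\dots*\mathbb Z_{p_n}$, where $n\ge3$ and $2\le p_i<\infty$, by adding $k$ generators and $k+1$ relators. Then $G$ has a nontrivial homomorphism to $\mathrm{SO}(3)$. If $G$ is perfect, then the $p_i$ are pairwise coprime and*

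1) *the factors have generators $a_i$ such that, for every $K$ and every homomorphism $\sigma\colon\Delta(p_1,\dots,p_n)\to K$, some homomorphism $G\to K$ sends each $a_i$ to a conjugate of $\sigma(d_i)$;*
2) *$G$ is large, unless $n=3$ and $\{p_1,p_2,p_3\}=\{2,3,5\}$;*
3) *$G$ is simple only if $G\cong\mathrm{Alt}_5$.*

A relator $u^p$ can be replaced by a new generator $a$ of order $p$ and the relator $a^{-1}u$. This gives the statement in the abstract.

**Corollary 3.** *Suppose that a group has a presentation with $k$ generators and at most $k+1$ relators, three of which are proper powers. Then it has a nontrivial homomorphism to $\mathrm{SO}(3)$. The only simple group with such a presentation is $\mathrm{Alt}_5=\langle x,y\mid x^2,y^3,(xy)^5\rangle$.*

Representations of the special groups $\langle x,y\mid x^p,y^q,u^r\rangle$ were constructed in [BMS87] and [Bo88]. The trivial groups $\langle x\mid x^2,x^3\rangle$ and $\langle x\mid x^2,x^3,x^5\rangle$ show that neither "three" nor "$k+1$" can be improved.

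We do not settle Gordon's conjecture for perfect factors, since the proof needs toral images. Nor do we obtain anything about two or more balanced relators.

The proof of the main theorem replaces degree by symplectic volume. We deform $w$ into the product of its projections and show that a signed volume of the space of solutions does not change. For the product, this volume is nonzero.

The symplectic input comes from Alekseev, Malkin, and Meinrenken [AMM98]. The invariance of such integrals under cobordism is the principle developed in [GGK02]. The side equations are handled by an equivariant version of the degree count of [GR62]. A different topological approach to singular equations is due to Klyachko and Thom [KT17]. We do not use [O26a] or [O26b].

## 3. Proof of Theorems 1 and 2 and Corollary 2

In this section we assume the main theorem. We also use Mal'cev's theorem that finitely generated linear groups are residually finite.

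**Proof of Theorem 1.** Suppose first that the $A_i$ are finite, and let $o_i$ be the order of $\pi_i(w)$. At least three of the $o_i$ exceed one. Hence $\Delta(o_1,\dots,o_n)$ is a group of motions of the sphere, the Euclidean plane, or the hyperbolic plane, and $d_i$ has order exactly $o_i$ in it. By Mal'cev's theorem, the same orders occur in a finite quotient $D$.

Let $N$ be a common multiple of $|D|,|A_1|,\dots,|A_n|$. Embed each of these groups in $\mathrm U(N)$ by a multiple of its regular representation. Every $o_i$th root of unity is then an eigenvalue of multiplicity $N/o_i$ for both $d_i$ and $\pi_i(w)$, so these two matrices are conjugate.

Since $d_1\cdots d_n=1$, condition (1) holds for $g=1$. The main theorem gives a homomorphism $G\to\mathrm U(N)$ that is injective on every $A_i$. Mal'cev's theorem, applied to its image, gives the required finite quotient.

In general, suppose that a nonidentity element $a\in A_i$ becomes trivial in $G$. A derivation of this equality involves finitely many letters, so we may assume that all the $A_j$ are finitely generated. Pass to finite quotients of them in which $a$ and all nontrivial elements $\pi_j(w)$ remain nontrivial. This contradicts the finite case. ∎

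**Lemma 1.** *Suppose that a quotient $G$ of $\Gamma$ by $k+1$ relators is perfect. Then these relators can be replaced by a nonsingular system $r_1,\dots,r_k$ and a balanced element $w$ such that $(\pi_1(w),\dots,\pi_n(w))$ generates $A_1\times\dots\times A_n$.*

**Proof.** The vectors of exponent sums of the relators generate $\mathbb Z^k$. Integer row operations therefore turn them into the standard basis and the zero vector. These operations are realised by multiplying, inverting, and permuting the relators, which does not change $G$.

Call the new relators $r_1,\dots,r_k,w$. In the abelianisation, $r_j$ eliminates $x_j$. What remains is the quotient of $\prod A_i$ by the element $(\pi_i(w))_i$, and this quotient is trivial. ∎

**Proof of Corollary 2.** Suppose that $k+1$ elements kill the free product. Then they also kill $\Gamma$, where $A_i=G_i/[G_i,G_i]\ne1$. By Lemma 1, the hypotheses of Theorem 1 hold. So $A_1$ embeds in the trivial group, which is absurd. ∎

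**Proof of Theorem 2.** If $G$ is not perfect, it maps onto a nontrivial finite cyclic subgroup of $\mathrm{SO}(3)$.

Let $G$ be perfect. By Lemma 1, the $p_i$ are pairwise coprime and $a_i=\pi_i(w)$ generates $\mathbb Z_{p_i}$. Assertion 1 is the main theorem with $\alpha_i(a_i)=\sigma(d_i)$ and $g=1$.

The angles $\pi\lfloor p_i/2\rfloor/p_i$, where $i=1,2,3$, lie in $[\pi/3,\pi/2]$ and are not all equal to $\pi/3$. So they are the angles of a spherical triangle. The rotations about its vertices through the doubled angles are nontrivial, have orders dividing the $p_i$, and have product one. Send $d_1,d_2,d_3$ to these rotations and the other $d_i$ to the identity. Assertion 1 now gives a nontrivial homomorphism $G\to\mathrm{SO}(3)$.

If $G$ is simple, this homomorphism is injective, and $G$ is finite by Mal'cev's theorem. The only finite simple subgroup of $\mathrm{SO}(3)$ is $\mathrm{Alt}_5$. This proves assertion 3.

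By Theorem 1, $G$ has a normal subgroup $H$ of finite index $j$ such that $a_i$ has order $p_i$ modulo $H$. Apply the Reidemeister–Schreier process. It gives $1+j(k+n-1)$ generators of $H$. Each of the $k+1$ added relators contributes $j$ relators, while $a_i^{p_i}$ contributes only $j/p_i$ up to conjugacy. So the number of generators exceeds the number of relators by
$$1+j\Bigl(n-2-\sum\frac1{p_i}\Bigr).$$
For pairwise coprime $p_i$, the expression in parentheses is positive except in the case $\{2,3,5\}$. A finitely presented group with at least two more generators than relators is large [BP78]. This proves assertion 2. ∎

## 4. Algebraic lemmata

Fix a maximal torus $T\subseteq K$, with Lie algebra $\mathfrak t$, dimension $l$, normaliser $N(T)$, and Weyl group $W$. Conjugating the $\alpha_i$, we may assume that their images lie in $T$. So it suffices to prove the main theorem when each $A_i$ is a copy of $T$ and $\alpha_i$ is the inclusion. We assume this from now on.

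Put $Y=(K/T)^n$ and $M=Y\times K^k$. A point $(y,x)\in M$ defines a homomorphism $\Gamma\to K$: a letter $t\in A_i$ goes to $y_ity_i^{-1}$, and the free generators go to the coordinates of $x$. Thus each $u\in\Gamma$ defines a real-analytic map $M\to K$, which we also denote by $u$.

These maps are equivariant, where $K$ acts on $K/T$ by left translations and on itself by conjugation. We write $r=(r_1,\dots,r_k)\colon M\to K^k$. Our task is to find a point of $M$ at which $r=1$ and $w=g$.

Put $t_i=\pi_i(w)$ and define
$$\Phi\colon Y\to K,\qquad \Phi(y)=y_1t_1y_1^{-1}\cdots y_nt_ny_n^{-1}.$$
Condition (1) means that $g\in\Phi(Y)$.

Call an element of $T$ *generic* if it generates a dense subgroup of $T$. Almost all elements of $T$ are generic, and the centraliser of a generic element is $T$. Until Section 7, we assume that
$$K\ne1\text{ is simply connected},\qquad n\ge2,\qquad t_1,\dots,t_n\text{ are generic}.\tag{2}$$
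Then $K$ is semisimple, $Y$ is identified with $C(t_1)\times\dots\times C(t_n)$, and $\Phi$ is the multiplication map.

Let $\mathcal L$ be the set of centralisers $Z(\xi)\subset K$ of nonzero vectors $\xi\in\mathfrak t$. Such a centraliser is a proper connected subgroup containing $T$. It is determined by the roots vanishing on $\xi$, so $\mathcal L$ is finite. For $L=Z(\xi)$, the vector $\xi$ is central in the Lie algebra of $L$, whence
$$\dim\bigl(T\cap[L,L]\bigr)<l.\tag{3}$$
Vectors of $\mathfrak t$ that are conjugate under $K$ are conjugate under $N(T)$. Therefore
$$\xi\in\mathfrak t\cap\operatorname{Ad}(h)\mathfrak t\quad\Longrightarrow\quad h\in Z(\xi)N(T).\tag{4}$$

**Lemma 2.** *The interior of $\Phi(Y)$ is dense in $\Phi(Y)$.*

**Proof.** Write $c_i=y_it_iy_i^{-1}$. After right translation to the Lie algebra $\mathfrak k$ of $K$, the image of the differential of $\Phi$ at $y$ is
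$$\sum_i\operatorname{Ad}(c_1\cdots c_{i-1})(1-\operatorname{Ad}c_i)\mathfrak k.$$
A vector orthogonal to this space, with respect to an invariant inner product, is fixed by $c_1$, hence by $c_2$, and so on.

Take $y_1=1$, and take $y_2$ outside the null set $\bigcup_{L\in\mathcal L}LN(T)$. A vector fixed by $c_1$ and $c_2$ lies in $\mathfrak t\cap\operatorname{Ad}(y_2)\mathfrak t$, which is zero by (4). So $\Phi$ is a submersion at some point.

Since $\Phi$ is analytic and $Y$ is connected, $\Phi$ is a submersion on a dense open set. The image of this set is open in $K$ and dense in $\Phi(Y)$. ∎

**Lemma 3.** *There are balanced elements $w_s\in\Gamma$, where $s\in[0,1]$, such that*

1) *$w_1=w$, and $\pi_i(w_s)=t_i$ for all $s$ and $i$;*
2) *$w_0(y,1)=\Phi(y)$ for all $y\in Y$;*
3) *all the $w_s$ are given by one word whose letters from the factors $A_i$ depend smoothly on $s$.*

**Proof.** Regard $t_i$ as an element of $A_i$. Then $c=w\,(t_1\cdots t_n)^{-1}$ lies in $[\Gamma,\Gamma]$, so $c=\prod[u_j,v_j]$ for some words $u_j,v_j$. Write each letter of $u_j$ and $v_j$ that belongs to a factor $A_i$ as $\exp\tau$, where $\tau\in\mathfrak t$, and replace it by $\exp(s\tau)$.

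We obtain $c_s\in[\Gamma,\Gamma]$ such that $c_1=c$ and $c_0$ is a word in the $x_j$ alone. The elements $w_s=c_st_1\cdots t_n$ have the required properties. ∎

Define the set of *walls*
$$B=\bigcup_{L\in\mathcal L}\ \bigcup_{\sigma_1,\dots,\sigma_n\in W}\sigma_1(t_1)\cdots\sigma_n(t_n)\,\bigl(T\cap[L,L]\bigr)\subset T.$$
By (3), it has measure zero. The point of the next lemma is that the walls do not move during the deformation.

**Lemma 4.** *If $w_s(y,x)\in T\setminus B$, then the stabiliser of $(y,x)$ in $T$ is finite.*

**Proof.** Otherwise, the stabiliser contains $\exp(\mathbb R\xi)$ for some nonzero $\xi\in\mathfrak t$. Put $L=Z(\xi)$. Then all coordinates of $x$ lie in $L$. Also $\xi\in\operatorname{Ad}(y_i)\mathfrak t$, so (4) gives $y_i=h_in_i$ with $h_i\in L$ and $n_i\in N(T)$.

Let $\sigma_i\in W$ be the class of $n_i$. A letter $t\in A_i$ is sent to $h_i\sigma_i(t)h_i^{-1}\in L$. Since $w_s$ is balanced and has projections $t_i$, computing modulo $[L,L]$ gives
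$$w_s(y,x)\in\sigma_1(t_1)\cdots\sigma_n(t_n)\,[L,L].$$
As $w_s(y,x)\in T$, it lies in $B$, a contradiction. ∎

## 5. Equivariant classes and volumes

We use the Cartan model of equivariant cohomology, with differential $d_K$ (see [GGK02], Appendix C). Three known facts are needed.

**Localisation** (Borel; see [AP93], Chapter 3). *Let $T$ act smoothly on a closed manifold $X$, and suppose that $X$ and the fixed set $X^T$ have the same sum of Betti numbers. Then the restriction $H_T^*(X)\to H_T^*(X^T)$ is injective.*

**Integration over a quotient** (see [GGK02]). Let $T$ act with finite stabilisers on a compact oriented manifold $Z$, possibly with boundary. By Cartan's theorem, $H_T^*(Z)$ is the cohomology of the complex of basic forms. Choose a connection form $(\theta_1,\dots,\theta_l)$. If $Z$ is closed and $\beta$ is a closed basic form of degree $\dim Z-l$, put
$$I_Z[\beta]=\int_Z\theta_1\wedge\dots\wedge\theta_l\wedge\beta.$$
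Up to normalisation, this is integration over the orbifold $Z/T$. It depends only on the class $[\beta]$ and has the following properties.

(I1) *If $Z=\partial Z'$, where $Z'$ is compact and oriented and $T$ acts on $Z'$ with finite stabilisers, then $I_Z$ vanishes on the classes that extend to $Z'$.*

(I2) *If $\tau\in H_T^*(Z)$ is the equivariant Poincaré dual of a closed oriented invariant submanifold $V$, then $I_Z(\tau\beta)=\pm I_V(\beta|_V)$.*

Property (I1) is Stokes' formula: the forms $d\theta_j\wedge\beta$ on $Z'$ are basic of degree greater than $\dim Z'-l$, so they vanish. Property (I2) is integration along the fibres of a tubular neighbourhood of $V$.

Finally, let $\eta_K$ be the equivariant Cartan 3-form on $K$ for the conjugation action. It is $d_K$-closed, and its components are differential forms of degrees 3 and 1. In particular, its pullback under a constant map is zero.

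**Theorem AMM** ([AMM98], Sections 3, 5, 6, and 7). *Let $K$ be simply connected, and let $\Phi\colon Y\to K$ be the multiplication map on a product of conjugacy classes. Then*

1) *there is an invariant 2-form $\omega$ on $Y$ with $d_K\omega=-\Phi^*\eta_K$;*
2) *if $\mu$ is a regular value of $\Phi$, the restriction of $\omega$ to $\Phi^{-1}(\mu)$ descends to a symplectic form on the orbifold $\Phi^{-1}(\mu)/Z(\mu)$, where $Z(\mu)$ is the centraliser of $\mu$;*
3) *the fibres of $\Phi$ are connected.*

We now extend $\omega$ over the deformation of Lemma 3. Put $\widehat M=M\times[0,1]$ and
$$H\colon\widehat M\to K,\qquad H(y,x,s)=w_s(y,x).$$
We identify $Y$ with $Y\times\{1\}\times\{0\}\subset\widehat M$. Then $H|_Y=\Phi$.

**Lemma 5.** *There is an equivariant form $\Omega$ of degree 2 on $\widehat M$ such that $d_K\Omega=-H^*\eta_K$ and $\Omega|_Y=\omega$.*

**Proof.** Let $\eta\in H^3(K)$ be the ordinary class underlying $\eta_K$. Since $H^1(K)=H^2(K)=0$, the Künneth formula gives $(uv)^*\eta=u^*\eta+v^*\eta$ for any maps $u,v\colon\widehat M\to K$.

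The map $H$ is a pointwise product of letters. A letter from a factor $A_i$ defines a map factoring through $Y\times[0,1]$. It contributes nothing to $H^*\eta$, because $H^3(Y)=0$. The contributions of the letters $x_j^{\pm1}$ cancel, because $w_s$ is balanced. Thus $H^*\eta=0$.

As $K$ is semisimple, $H^i(BK)=0$ for $i=1,2,3$. The spectral sequence of the Borel fibration then shows that $H_K^3(\widehat M)\to H^3(\widehat M)$ is injective. Therefore $-H^*\eta_K=d_K\Omega'$ for some $\Omega'$.

The form $\Omega'|_Y-\omega$ is $d_K$-closed. Subtracting its pullback under the projection $\widehat M\to Y$ from $\Omega'$, we obtain $\Omega$. ∎

Let $\delta\in H_T^{k\dim K}(K^k)$ be the equivariant Poincaré dual of the identity element. Its restriction to $K^k\setminus\{1\}$ is zero. Denote the projection $M\to K^k$ by $x$. For $k=0$, we have $\delta=1$ and $\det E=1$.

**Lemma 6.** *In $H_T^*(M)$, we have $r^*\delta=(\det E)^l\,x^*\delta$.*

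**Proof.** The fixed set $M^T$ is $W^n\times T^k$. The sums of Betti numbers of $K/T$ and $K$ are $|W|$ and $2^l$, respectively. So both $M$ and $M^T$ have total Betti number $|W|^n2^{lk}$. By localisation, it suffices to check the equality on each component $\{\sigma\}\times T^k$ of $M^T$.

The normal bundle of $T^k$ in $K^k$ is $T^k\times(\mathfrak k/\mathfrak t)^k$. Hence $\delta|_{T^k}=e\cdot\nu$, where $e\in H^*(BT)$ is the Euler class of the representation $(\mathfrak k/\mathfrak t)^k$, and $\nu\in H^{lk}(T^k)$ is the class dual to a point.

On our component, $x$ is the identity map of $T^k$. The map $r$ is a translate of the endomorphism of $T^k$ with matrix $E$, and this endomorphism has degree $(\det E)^l$. So both sides restrict to $(\det E)^l\,e\cdot\nu$. ∎

## 6. Proof of the main theorem. The generic case

Assume (2). The set
$$S=\{w(m)\mid m\in M,\ r(m)=1\}$$
is closed and invariant under conjugation. We must show that $\Phi(Y)\subseteq S$. By Lemma 2, it is enough to show that almost every interior point of $\Phi(Y)$ lies in $S$.

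By Sard's theorem and the Weyl integration formula, almost every such point is conjugate to an element $\mu\in T\cap\Phi(Y)$ with the following properties:

a) $\mu$ is generic and $\mu\notin B$;

b) $\mu$ is a regular value of each of the maps $H$, $w_0$, $w_1$, and $\Phi$.

Fix such a $\mu$ and suppose that $\mu\notin S$. Put
$$Z=H^{-1}(\mu),\qquad Z_0=w_0^{-1}(\mu),\qquad Z_1=w_1^{-1}(\mu),\qquad V=\Phi^{-1}(\mu).$$
By b), $Z$ is a compact manifold with boundary $Z_0\sqcup Z_1$. It is orientable, since $\widehat M$ is orientable and the normal bundle of $Z$ is trivial. The torus $T$ acts on $Z$, and the stabilisers are finite by a) and Lemma 4.

The manifold $V$ is nonempty. By Theorem AMM, it is connected and $\omega$ induces a symplectic form on $V/T$. Let $2d=\dim V-l$. The form $\theta_1\wedge\dots\wedge\theta_l\wedge\omega^d$ vanishes nowhere on the connected manifold $V$, so
$$I_V[\omega^d]\ne0.\tag{5}$$

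The map $H$ is constant on $Z$. By Lemma 5, the restriction of $\Omega$ to $Z$ is therefore $T$-equivariantly closed. It defines a class $[\Omega]\in H_T^2(Z)$. Regard $r$ as a map on $\widehat M$ independent of $s$, and consider the class
$$\beta=r^*\delta\cdot[\Omega]^d\in H_T^*(Z).$$
Its degree is $k\dim K+2d=\dim Z-1-l$.

Since $\mu\notin S$, the map $r$ does not take the value $1$ on $Z_1$. So $\beta|_{Z_1}=0$. By (I1),
$$I_{Z_0}(\beta)=0.\tag{6}$$

On the other hand, Lemma 3 shows that the preimage of $1$ under $x\colon Z_0\to K^k$ is $V$. Moreover, $1$ is a regular value of this map. Indeed, $\Phi$ is a submersion at each point of $V$, so the effect on $w_0$ of any infinitesimal change of $x$ can be cancelled by a change of $y$.

Thus the restriction of $x^*\delta$ to $Z_0$ is the equivariant Poincaré dual of $V$. Lemma 6, property (I2), and (5) give
$$I_{Z_0}(\beta)=(\det E)^l\,I_{Z_0}\bigl(x^*\delta\cdot[\Omega]^d\bigr)=\pm(\det E)^l\,I_V[\omega^d]\ne0.$$
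This contradicts (6). Hence $\mu\in S$, and the main theorem holds under assumption (2).

## 7. Proof of the main theorem. The general case

Suppose first that $K\ne1$ is simply connected. Adding factors that do not occur in the words, we may assume that $n\ge2$. By (1),
$$g=\prod_i h_it_ih_i^{-1}\quad\text{for some }h_i\in K.$$
Choose sequences $\varepsilon_i^{(m)}\in A_i=T$ tending to $1$ such that all the elements $t_i\varepsilon_i^{(m)}$ are generic. Put
$$w^{(m)}=w\,\varepsilon_1^{(m)}\cdots\varepsilon_n^{(m)}\in\Gamma,\qquad g^{(m)}=\prod_i h_it_i\varepsilon_i^{(m)}h_i^{-1}\in K.$$
By Section 6, for each $m$ there is a point of $M$ at which $r=1$ and $w^{(m)}=g^{(m)}$. The maps $w^{(m)}$ converge uniformly to $w$, and $g^{(m)}\to g$. Since $M$ is compact, these points have a convergent subsequence. At its limit, $r=1$ and $w=g$.

If $K$ is a torus, possibly trivial, then $w$ is the constant map with value $t_1\cdots t_n=g$. The map $r\colon K^k\to K^k$ is surjective, because $\det E\ne0$. So the theorem holds for tori.

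Solving the equations componentwise, we obtain the theorem for the direct product of a torus and a simply connected group. Every compact connected Lie group $K$ has a finite covering group $\widetilde K$ of this form, and the preimage of $T$ is a maximal torus $\widetilde T$ of $\widetilde K$.

Lift to $\widetilde T$ every letter of $r_1,\dots,r_k,w$ that belongs to a factor $A_i$. The exponent sums of the $x_j$ do not change. The projections of the lifted word $w$ are lifts of the $t_i$, so some lift of $g$ satisfies (1) in $\widetilde K$. Solve the lifted system in $\widetilde K$ and project the solution to $K$. The main theorem is proved. ∎
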